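\documentclass[12pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\coev}{\mathrm{coev}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\FP}{\mathrm{FPdim}}
\newcommand{\qexp}{\mathrm{qexp}}
\newcommand{\ot}{\otimes}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}

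\begin{document}

\title{\bf Logarithmic Rotation Traces, Cauchy's Theorem and Hopf Algebras of Dimension $pq$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every complex Hopf algebra whose dimension is a product of two
distinct primes is a group algebra or the dual of one. This is a consequence of
Cauchy's theorem, which we establish for all finite tensor categories, with no
assumption of semisimplicity or pivotality: the Frobenius--Perron dimension and
the quasi-exponent have the same prime divisors. We also show that a
finite-dimensional complex Hopf algebra of finite exponent is semisimple,
answering a question of Etingof and Gelaki, and that fusion categories of odd
Frobenius--Perron dimension are pivotal. The proofs use the operator that rotates
the factors of a tensor power. Like pseudotraces of logarithmic intertwining
operators, the traces of these operators satisfy linear equations governed by a
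unipotent monodromy, and we compare the solutions of these equations with
congruences for the eigenvalues.
\end{abstract}

\section{Introduction}

The classification of Hopf algebras by dimension begins with the theorem of Kac
and Zhu \cite{Z} that a complex Hopf algebra of prime dimension is a group
algebra. Dimension $p^2$ was completed by Ng \cite{N1}. For distinct primes $p$
and $q$, a semisimple Hopf algebra of dimension $pq$ is a group algebra or the
dual of one \cite{EG1,GW}, and it has long been expected that there are no
others. Ng proved this in dimension $2p$ \cite{N2}. For odd primes $p<q$, Etingof
and Gelaki proved it when $q\le 2p+1$ \cite{EG4}, and Ng when $q\le 4p+11$
\cite{N3}; the last is the best general result known to us. By \cite{N1}, a
counterexample would be a Hopf algebra of odd dimension in which the square of
the antipode has even order.

The order of the antipode is closely tied to the exponent, introduced by Kashina
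\cite{K} and by Etingof and Gelaki \cite{EG2}. The exponent of a semisimple Hopf
algebra is finite, and it was asked in \cite{EG2} whether the converse holds in
characteristic zero. Li and Zhu \cite{LZ} proved the converse for Hopf algebras
whose coradical is a Hopf subalgebra. The quasi-exponent \cite{EG3,E} is a
substitute that is always finite. Kashina, Sommerh\"auser and Zhu \cite{KSZ}
proved Cauchy's theorem for semisimple Hopf algebras: the dimension and the
exponent have the same prime divisors. This was extended to semisimple quasi-Hopf
algebras in \cite{NS} and to spherical fusion categories in \cite{BNRW}. All three
proofs use semisimplicity and a pivotal structure.

Our approach has a parallel in the work of Fiordalisi \cite{F} on logarithmic
conformal field theory. Building on \cite{H} and \cite{Miy}, he considers
pseudotraces of products of intertwining operators over projective modules.
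The cyclic property allows one operator to be carried around all the others,
and together with a finiteness condition this leads to linear differential
equations. The nilpotent part of $L(0)$ is kept throughout, and it appears as
powers of $\log q$ in the solutions.

In this paper we work in a braided finite tensor category. We
move one factor of a tensor power $P^{\ot n}$ of a projective object around the
others. The cyclic property of the trace produces a linear function, in the role
of the pseudotrace, that expresses the trace of this rotation through the $n$-th
power of a single monodromy operator. We obtain a difference equation in $n$, and
the logarithmic terms become powers of $n$. The eigenvalues of the rotation are
roots of unity, so the same traces obey congruences as $n$ runs through prime
powers. Comparing the two descriptions gives one half of Cauchy's theorem and the
theorem on exponents. The other half comes from the action of the Galois group on
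the eigenvalues.

Several ingredients are due to others. In the pivotal semisimple case, traces of
rotations are the higher Frobenius--Schur indicators, and the use of their
congruences and Galois properties in Cauchy's theorem comes from \cite{KSZ} and
\cite{NS}. Linear recurrences for indicators of nonsemisimple Hopf algebras were
found by Kashina, Montgomery and Ng \cite{KMN} and studied by Shimizu \cite{S1};
Proposition \ref{rec} is a categorical version. The last step in the proof of
Theorem \ref{ss} is the argument of Lorenz \cite{L} and Etingof--Ostrik \cite{EO}
for the degeneracy of the Cartan matrix. What we add is the passage to the
$p$-adic limit along $n=p^j$, which removes the need for semisimplicity and for a
pivotal structure.

\subsection{Summary of results}

In Section \ref{s1} we recall the facts we need about a braided finite tensor
category $\B$. We write $N(\B)$ for the least positive integer $N$ such that the
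$N$-th power of the squared braiding is unipotent. For $\B$ factorizable and $P$
projective, we consider the rotation $\beta$ of $P^{\ot n}$ and show that
\[
 a_n(P)=\tr\big(\beta^{\,n-1}\,\big|\,\Hom(\one,P^{\ot n})\big)
\]
is a polynomial in $n$ on the progression $n\equiv 1\pmod{N(\B)}$
(Proposition \ref{rec}).

In Section \ref{s2} we prove that every prime divisor of $N(\B)$ divides
$\FP(\B)$ (Theorem \ref{vafa}). For factorizable $\B$ we prove the converse
(Theorem \ref{cauchy}), and we show that $\B$ is semisimple if its squared
braiding is diagonalizable (Theorem \ref{ss}).

In Section \ref{s3} we apply these theorems to Drinfeld centers. We obtain
Cauchy's theorem for finite tensor categories (Theorem \ref{cat}) and the
pivotality of fusion categories of odd dimension (Corollary \ref{piv}). For a
finite-dimensional Hopf algebra $H$ with antipode $S$ we show (Theorem \ref{hopf})
that
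\[
 p\mid\dim H\iff p\mid\qexp(H),\qquad\qquad
 \exp(H)<\infty\iff H\text{ is semisimple},
\]
and that every prime dividing the order of $S^2$ divides $\dim H$. The
classification in dimension $pq$ follows (Theorem \ref{pq}). Remark \ref{direct}
gives a second proof of the step needed there, which uses no category theory.

We work over $\C$. Since each object considered is defined over a finitely
generated field, the results hold over any algebraically closed field of
characteristic zero.

\section{Rotation operators}\label{s1}

\subsection{Braided finite tensor categories}

In this section we fix notation and recall some standard results. For details,
see \cite[Chapters 4, 6 and 8]{EGNO}.

Let $\B$ be a braided finite tensor category with braiding $c$. We suppress
associativity and unit constraints. The left dual $X^*$ comes with
$\ev_X:X^*\ot X\to\one$ and $\coev_X:\one\to X\ot X^*$. The tensor product is exact
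in each variable. Projective and injective objects coincide, and they are closed
under duals and under tensoring with arbitrary objects. The category is
semisimple if and only if $\one$ is projective.

The letter $L$ will run over the isomorphism classes of simple objects. Let $P_L$
be the projective cover of $L$, and let $d_L=\FP(L)$, a positive algebraic
integer. We denote by $\Gr(\B)$ the Grothendieck ring, and by $K(\B)$ the
Grothendieck ring of projective objects, which need not have a unit. Both are
commutative. Set
\[
 h(X)=\dim\Hom(\one,X),\qquad R=\sum_L d_L[P_L],\qquad
 f=\FP(\B)=\sum_L d_L\,\FP(P_L).
\]
Extending $h$ linearly to $K(\B)\ot\C$, we have
\begin{equation}\label{reg}
 R^2=fR,\qquad h(R)=1 .
\end{equation}
The first identity follows from $[X]R=\FP(X)R$. The second holds because exactly
one $P_L$ has socle $\one$, and the corresponding $L$ is invertible
\cite[Sections 6.1 and 6.4]{EGNO}.

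The \emph{monodromy} of $X$ and $Y$ is $M_{X,Y}=c_{Y,X}c_{X,Y}$. We use the
following form of Vafa's theorem.

\begin{thm}[\cite{E}]
There is a positive integer $N$ such that $M_{X,Y}^N$ is unipotent for all objects
$X$, $Y$ of $\B$.
\end{thm}

We let $N=N(\B)$ be the least such integer, and $\mu_N$ the group of $N$-th roots
of unity. Every object is a quotient of a sum of copies of one projective
generator, and $M$ is natural. Hence there is a least $e\ge1$ such that
\begin{equation}\label{pi}
 (M_{X,Y}^N-\id)^e=0\qquad\text{for all }X,Y.
\end{equation}
We have $e=1$ exactly when all monodromies are diagonalizable.

An object of the Drinfeld center $\cZ(\B)$ is an object $Z$ with a half-braiding
$\gamma_Y:Z\ot Y\to Y\ot Z$. Each $X$ in $\B$ gives two such objects,
$\iota(X)=(X,c_{X,-})$ and $\iota'(X)=(X,c_{-,X}^{-1})$.

\begin{defn}
The category $\B$ is \emph{factorizable} if $\iota$ and $\iota'$ induce an
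equivalence $\B\boxtimes\B^{\mathrm{rev}}\simeq\cZ(\B)$.
\end{defn}

This is equivalent to the triviality of the M\"uger center \cite{S2}. The only
consequence we need is that every object of $\cZ(\B)$ is a quotient of a direct
sum of objects $\iota'(Y)\ot\iota(X)$.

\subsection{Rotations and full twists}

For objects $X_1,\dots,X_n$, the \emph{rotation} is
\[
 \beta=c_{X_1,\,X_2\ot\cdots\ot X_n}:\ X_1\ot X_2\ot\cdots\ot X_n\longrightarrow
 X_2\ot\cdots\ot X_n\ot X_1 .
\]
The composite of $n$ successive rotations is the \emph{full twist}
$\Theta_{X_1,\dots,X_n}$, an automorphism of $X_1\ot\cdots\ot X_n$. It is the
identity for $n=1$. For $1\le r<n$ we have the braid group identity
\begin{equation}\label{twist}
 \Theta_{X_1,\dots,X_n}=M_{X_1\ot\cdots\ot X_r,\;X_{r+1}\ot\cdots\ot X_n}\circ
 (\Theta_{X_1,\dots,X_r}\ot\Theta_{X_{r+1},\dots,X_n}).
\end{equation}
The two factors on the right commute by naturality of $M$. By induction, the
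$N$-th power of every full twist is unipotent.

We also need the morphisms $\kappa_X=c_{X,X^*}\coev_X:\one\to X^*\ot X$. For
$v:\one\to X$, with dual $v^*:X^*\to\one$, naturality of $c$ gives
\begin{equation}\label{kv}
 (v^*\ot\id_X)\,\kappa_X=v .
\end{equation}

\begin{lemma}\label{nest}
For all $X$ and $Y$,
\[
 (\id_{Y^*}\ot\kappa_X\ot\id_Y)\,\kappa_Y=(\id_{Y^*\ot X^*}\ot M_{X,Y})\,\kappa_{X\ot Y}.
\]
\end{lemma}

\begin{proof}
Naturality gives $c_{U,V^*\ot V}(\id_U\ot\kappa_V)=\kappa_V\ot\id_U$. By the hexagon
axiom this means
\[
 (c_{U,V^*}\ot\id_V)(\id_U\ot\kappa_V)=(\id_{V^*}\ot c_{U,V}^{-1})(\kappa_V\ot\id_U).
\]
We apply this first with $(U,V)=(X,Y)$ and then with $(U,V)=(Y,X)$:
\begin{align*}
 \kappa_{X\ot Y}
 &=(\id_{Y^*}\ot c_{X\ot Y,X^*})(\id_{Y^*}\ot c_{X,Y}^{-1}\ot\id_{X^*})(\kappa_Y\ot\coev_X)\\
 &=(\id_{Y^*\ot X^*}\ot c_{X,Y}^{-1})(\id_{Y^*}\ot c_{Y\ot X,X^*})(\kappa_Y\ot\coev_X)\\
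 &=(\id_{Y^*\ot X^*}\ot c_{X,Y}^{-1}c_{Y,X}^{-1})(\id_{Y^*}\ot\kappa_X\ot\id_Y)\,\kappa_Y .\qedhere
\end{align*}
\end{proof}

\subsection{A difference equation for rotation traces}

In this section $\B$ is factorizable and $P$ is a projective object. We write
$X_n=P^{\ot n}$. Let $\beta_n$ be the rotation of $X_n$ and $\Theta_n=\beta_n^n$ the
full twist. Both act on $\Hom(\one,X_n)$ by composition.

\begin{defn}
For $n\ge1$, the $n$-th \emph{rotation trace} of $P$ is
\[
 a_n(P)=\tr\big(\beta_n^{\,n-1}\,\big|\,\Hom(\one,X_n)\big).
\]
\end{defn}

In particular $a_1(P)=h(P)$. We shall write all these numbers in terms of one
operator and one linear function.

Let $Q$ be the right dual of $P$. Thus $Q$ is projective, $Q^*=P$, and we have
$\coev_Q:\one\to Q\ot P$ and $\ev_Q:P\ot Q\to\one$. The coend
\[
 T=\int^{X\in\B}X^*\ot Q\ot X,\qquad i_X:X^*\ot Q\ot X\to T,
\]
exists. It is an object of $\cZ(\B)$, with half-braiding determined by
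\begin{equation}\label{half}
 \gamma_Y\,(i_X\ot\id_Y)=(\id_Y\ot i_{X\ot Y})(\coev_Y\ot\id_{X^*\ot Q\ot X\ot Y});
\end{equation}
see \cite{DS,BV}. Let $W=c_{P,T}\gamma_P$, an automorphism of $T\ot P$.

\begin{lemma}\label{Wpoly}
We have $(W^N-\id)^e=0$.
\end{lemma}

\begin{proof}
The automorphism $c_{P,Z}\gamma_P$ of $Z\ot P$ is defined for every $Z$ in
$\cZ(\B)$ and is natural in $Z$. For $Z=\iota'(Y)\ot\iota(X)$ it equals
$\id_Y\ot M_{X,P}$. Since $T$ is a quotient of a sum of such objects, the claim
follows from (\ref{pi}).
\end{proof}

For a morphism $g:\one\to X^*\ot Q\ot X\ot P$, define a linear operator $\Phi_g$ on
$\Hom(\one,X)$ by
\begin{equation}\label{Phi}
 \Phi_g(v)=(\id_X\ot\ev_Q)\;c_{X\ot P,Q}^{-1}\;(v^*\ot\id_{Q\ot X\ot P})\;g .
\end{equation}

\begin{lemma}\label{phi}
There is a linear function $\phi$ on $\Hom(\one,T\ot P)$ such that
\[
 \phi\big((i_X\ot\id_P)\,g\big)=\tr\,\Phi_g\qquad\text{for all $X$ and $g$}.
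\]
\end{lemma}

\begin{proof}
Let $s:X\to Y$ and $g:\one\to Y^*\ot Q\ot X\ot P$. Formula (\ref{Phi}) defines a map
$\Psi:\Hom(\one,Y)\to\Hom(\one,X)$. If we compose $g$ with $s^*$ in the first
factor, the associated operator is $v\mapsto\Psi(sv)$. If we compose $g$ with $s$
in the third factor, it is $v\mapsto s\Psi(v)$. These operators have the same
trace, so the functions $g\mapsto\tr\,\Phi_g$ are dinatural in $X$.

The functor $\Hom(\one,-\ot P)\cong\Hom(Q,-)$ is exact. Its linear dual is
therefore represented by an object $I$. Our functions correspond to a dinatural
family of morphisms $X^*\ot Q\ot X\to I$, which factors through $T$. The resulting
morphism $T\to I$ corresponds to $\phi$.
\end{proof}

\begin{prop}\label{rec}
Let $\eta=(i_\one\ot\id_P)\coev_Q$. Then
\[
 a_n(P)=\phi(W^n\eta)\qquad\text{for all } n\ge1 .
\]
Consequently there is a polynomial $A_P$ of degree less than $e$ such that
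$a_n(P)=A_P(n)$ for all positive $n\equiv1\pmod N$.
\end{prop}

\begin{proof}
Let $g:\one\to U$, where $U=X^*\ot Q\ot X\ot P$. By (\ref{half}), the naturality of
$c$, and the identity $c_{P,U}(\id_P\ot g)=g\ot\id_P$,
\begin{align*}
 W(i_X\ot\id_P)\,g&=(i_{X\ot P}\ot\id_P)\;c_{P,P^*\ot U}\,(\coev_P\ot g)\\
 &=(i_{X\ot P}\ot\id_P)(\id_{P^*}\ot g\ot\id_P)\,\kappa_P .
\end{align*}
Hence $W^n\eta=(i_{X_n}\ot\id_P)g_n$, where $g_0=\coev_Q$ and
$g_{n+1}=(\id_{P^*}\ot g_n\ot\id_P)\kappa_P$. So $g_n$ consists of $n$ nested copies
of $\kappa_P$ with $\coev_Q$ inserted in the middle. Lemma \ref{nest} and
(\ref{twist}) give, by induction,
\[
 g_n=(\id_{X_n^*}\ot\coev_Q\ot\Theta_n)\,\kappa_{X_n}.
\]
Here the target $X_n^*\ot Q\ot P\ot X_n$ is read as $X_n^*\ot Q\ot X_n\ot P$.

Let $v:\one\to X_n$ and put $y=\Theta_nv$. By (\ref{kv}),
$(v^*\ot\id)g_n=\coev_Q\ot y$. Since $y$ has source $\one$, it passes through any
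braiding, so
\[
 c_{X_{n+1},Q}^{-1}(\coev_Q\ot y)=(\id_P\ot y\ot\id_Q)\,c_{P,Q}^{-1}\,\coev_Q
 =c_{P,X_n\ot Q}^{-1}(y\ot\coev_Q).
\]
We now apply $\id_{X_n}\ot\ev_Q$. By naturality of $c_{P,-}^{-1}$ and the rigidity
axiom,
\[
 \Phi_{g_n}(v)=c_{P,X_{n-1}}^{-1}(\id_{X_{n-1}}\ot\ev_Q\ot\id_P)(y\ot\coev_Q)
 =\beta_n^{-1}y=\beta_n^{\,n-1}v .
\]
The first assertion follows from Lemma \ref{phi}. By Lemma \ref{Wpoly}, the $e$-th
finite difference of the sequence $m\mapsto a_{1+Nm}(P)$ vanishes. This gives the
second assertion.
\end{proof}

\section{Prime divisors and semisimplicity}\label{s2}

\subsection{Prime divisors of the order of the monodromy}

In this section $\B$ is any braided finite tensor category, and $\ell$ is a prime.
The tool is the following elementary fact.

\begin{lemma}\label{galois}
Let $k\subset\C$ be a finitely generated field. There is an integer $b\ge0$ with
the following property. If $j\ge b$, and all roots of a polynomial in $k[x]$ are
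roots of unity of order divisible by $\ell^{j+1}$, then its degree is divisible by
$\ell^{j-b}$.
\end{lemma}

\begin{proof}
The algebraic numbers in $k$ form a number field $k_0$. Let $\ell^b$ be the exact
power of $\ell$ dividing $[k_0:\Q]$. We may assume that the polynomial is
irreducible. If $\zeta$ is a root, then the minimal polynomial of $\zeta$ over $k$
has algebraic coefficients, so its degree is $[k_0(\zeta):k_0]$. Now
$[k_0(\zeta):k_0][k_0:\Q]$ is a multiple of $[\Q(\zeta):\Q]$, hence of $\ell^j$.
\end{proof}

We choose $k$ as follows. The category $\B$ is equivalent to the category of
finite-dimensional modules over a finite-dimensional algebra $E$. The tensor
product, being exact, is given by a finite-dimensional $(E,E\ot E)$-bimodule. The
associativity constraint and the braiding are given by isomorphisms of
finite-dimensional bimodules. Fix bases, and let $k$ be generated by $\mu_N$ and
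the finitely many entries of these data, of the simple modules $L$, and of
idempotents defining the $P_L$. Then the spaces $\Hom(P_L,L_1\ot\cdots\ot L_n)$,
for simple $L_i$, and the rotation maps between them, are all defined over $k$.
Let $b$ be as in Lemma \ref{galois}.

Let $G$ be the Sylow $\ell$-subgroup of $\mu_N$. For $\xi\in G$, let
$(X_1\ot\cdots\ot X_n)_\xi$ be the sum of the generalized eigenspaces of
$\Theta_{X_1,\dots,X_n}$ for the eigenvalues whose $\ell$-part is $\xi$. This is an
exact functor of each $X_i$. We define a $\Z[G]$-bilinear product on
$\Gr(\B)\ot\Z[G]$ by
\[
 [X]*[Y]=\sum_{\xi\in G}[(X\ot Y)_\xi]\,\xi .
\]
By (\ref{twist}), with any placement of brackets,
\begin{equation}\label{star}
 [X_1]*\cdots*[X_n]=\sum_{\xi\in G}[(X_1\ot\cdots\ot X_n)_\xi]\,\xi ,
\end{equation}
so the product is associative. It is commutative because $c_{X,Y}$ intertwines
$M_{X,Y}$ and $M_{Y,X}$. Its unit is $[\one]$. Sending every $\xi$ to $1$ gives a
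ring homomorphism onto $\Gr(\B)$.

\begin{prop}\label{div}
Let $t_L$ be commuting variables, and let $n=\ell^j$ with $j\ge b$. For $\xi\ne1$,
the coefficient of $\xi$ in
\[
 \Big(\sum_L t_L[L]\Big)^{*n}
\]
lies in $\ell^{j-b}\,\Gr(\B)[t_L]$.
\end{prop}

\begin{proof}
Fix a monomial of degree $n$ in the $t_L$. Let $U$ be the direct sum of the
products $L_1\ot\cdots\ot L_n$ for which $t_{L_1}\cdots t_{L_n}$ is this monomial.
The rotations define an automorphism $\beta$ of $U$, and $\beta^n$ is the full twist
on each summand. By (\ref{star}), we must show that the multiplicity of each simple
object $L$ in $U_\xi$ is divisible by $\ell^{j-b}$.

The characteristic polynomial of $\beta$ on $\Hom(P_L,U)$ lies in $k[x]$, and its
roots $\lambda$ satisfy $\lambda^n\in\mu_N$. The multiplicity in question is the
number of roots, counted with multiplicity, for which the $\ell$-part of
$\lambda^n$ is $\xi$. Since $\mu_N\subset k$, this set of roots is stable under the
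Galois group of $k$, so it is the set of roots of a factor in $k[x]$. Since
$\xi\neq1$, each of these roots has order divisible by $\ell^{j+1}$. Lemma
\ref{galois} applies.
\end{proof}

\begin{thm}\label{vafa}
Let $\B$ be a braided finite tensor category. If a prime $\ell$ divides $N(\B)$,
then $\FP(\B)$ lies in every prime ideal above $\ell$.
\end{thm}

\begin{proof}
Let $F$ be a number field containing the $d_L$. Suppose that $\fl$ is a prime of
$F$ above $\ell$ with $f\notin\fl$, and let $O$ be the valuation ring of $\fl$. We
shall show that $\ell$ does not divide $N$.

The image of $R/f$ in $\Gr(\B)\ot O$ has the form $\epsilon=\sum_L r_L[L]$, where
each $r_L\in O$ is a positive real number. By (\ref{reg}), $\epsilon^2=\epsilon$.
Let $\Lambda=\Gr(\B)\ot O[G]$ with the product $*$, and let
$x=\sum_Lr_L[L]\in\Lambda$. Let $J$ be the kernel of the homomorphism
$\Lambda\to\Gr(\B)\ot O$, and put $\fa=\ell\Lambda+J$. The ideal $J$ is generated by
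the elements $\xi-1$. As $G$ is an $\ell$-group, some power of $\fa$ is contained in
$\ell\Lambda$.

Let $n=\ell^j$ with $j\ge b$, and write $x^{*n}=\sum_\xi y_\xi\,\xi$. By Proposition
\ref{div}, $y_\xi$ is divisible by $\ell^{j-b}$ for $\xi\ne1$. Moreover
$\sum_\xi y_\xi=\epsilon^n=\epsilon$. Therefore
\begin{equation}\label{lim}
 x^{*n}\equiv x\pmod{\ell^{j-b}\Lambda}.
\end{equation}
On the other hand, $x*x\equiv x\pmod\fa$. In a commutative ring with $\ell\in\fa$,
a congruence modulo $\fa^i$, $i\ge 1$, becomes a congruence modulo $\fa^{i+1}$ on
taking $\ell$-th powers. Hence
\[
 x^{*n}*x^{*n}\equiv x^{*n}\pmod{\fa^{j+1}} .
\]
Together with (\ref{lim}), this gives $x*x-x\in\ell^{j-b}\Lambda+\fa^{j+1}$ for all
$j\ge b$. Since $\Lambda$ is a finite free $O$-module, we conclude that $x*x=x$.

For $\xi\ne1$, the coefficient of $\xi$ in this identity reads
\[
 \sum_{L,L'}r_Lr_{L'}\,[(L\ot L')_\xi]=0 .
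\]
All the $r_L$ are positive, so $(L\ot L')_\xi=0$ for all $L$ and $L'$. By exactness,
$(X\ot Y)_\xi=0$ for all $X$ and $Y$. Thus all eigenvalues of all monodromies have
order prime to $\ell$, and so does $\mu_N$ by the minimality of $N$.
\end{proof}

\subsection{The constant term of the rotation traces}

From now until the end of Section \ref{s2}, $\B$ is factorizable. We compare the
polynomials $A_P$ of Proposition \ref{rec} with the dimensions $h(P^{\ot n})$.

\begin{lemma}\label{cong}
Let $P$ be projective.
\begin{enumerate}
\item The coefficients of $A_P$ are algebraic numbers.
\item Let $p$ be a prime, and let $n=p^j>1$ satisfy $n\equiv1\pmod N$. Then
$A_P(n)$ is an algebraic integer, and it is congruent to $h(P^{\ot n})$ modulo
every prime ideal above $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $n\equiv1\pmod N$, then $(\beta_n^{\,n-1})^n=\Theta_n^{\,n-1}$ is unipotent. Hence
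$A_P(n)=a_n(P)$ is a sum of $h(P^{\ot n})$ roots of unity of order dividing $n$. The
first assertion follows by interpolation. The second holds because a root of unity
of $p$-power order is congruent to $1$ modulo every prime above $p$.
\end{proof}

\begin{thm}\label{cauchy}
Let $\B$ be a factorizable braided finite tensor category. If $\FP(\B)$ lies in a
prime ideal above $p$, then $p$ divides $N(\B)$.
\end{thm}

\begin{proof}
Let $F$ be a number field containing the $d_L$ and the coefficients of the
polynomials $A_{P_L}$, and set
\[
 C=\sum_L d_L\,A_{P_L}(0)\in F .
\]
Let $p$ be a prime not dividing $N$, and let $\fp$ be a prime of $F$ above $p$. We
take $n=p^j$, where $j$ is a large multiple of both the residue degree of $\fp$ and
the order of $p$ modulo $N$.

As $j$ grows, $A_{P_L}(n)$ converges $\fp$-adically to $A_{P_L}(0)$. By Lemma
\ref{cong}, $A_{P_L}(0)$ is integral at $\fp$, and for large $j$
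\[
 h(P_L^{\ot n})\equiv A_{P_L}(0)\pmod\fp .
\]
Since $K(\B)$ is commutative, $R^n\equiv\sum_Ld_L^{\,n}[P_L]^n\pmod p$. Also
$d_L^{\,n}\equiv d_L\pmod\fp$ by the choice of $j$. Applying $h$ and using
(\ref{reg}), we obtain
\begin{equation}\label{fC}
 f^{\,n-1}=h(R^n)\equiv\sum_Ld_L\,h(P_L^{\ot n})\equiv C\pmod\fp .
\end{equation}

For all but finitely many $\fp$ we have $f\notin\fp$, and then
$f^{\,n-1}\equiv1\pmod\fp$. So $C\equiv1$ modulo infinitely many primes, and $C=1$.
Now (\ref{fC}) shows that $f\notin\fp$ for every $\fp$ not dividing $N$.
\end{proof}

\subsection{Logarithmic terms}

We next show that if $\B$ is not semisimple, then some $A_P$ has positive degree.
In other words, the logarithmic terms in the rotation traces cannot all vanish.

\begin{thm}\label{ss}
A factorizable braided finite tensor category is semisimple if all its monodromies
are diagonalizable.
\end{thm}

\begin{proof}
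The hypothesis says that $e=1$. So each $A_P$ is constant, equal to $a_1(P)=h(P)$.
By Lemma \ref{cong},
\begin{equation}\label{hP}
 h(P)\equiv h(P^{\ot n})\pmod p
\end{equation}
whenever $n=p^j>1$ and $n\equiv1\pmod N$. Such an $n$ exists for every prime $p$
not dividing $N$.

Let $P$ and $P'$ be projective objects with the same class in $\Gr(\B)$. If $U$ is
projective, then $h(Y\ot U)$ and $h(U\ot Y)$ depend only on the class of $Y$ in
$\Gr(\B)$. Hence for $n\ge2$
\[
 h(P^{\ot n})=h(P'^{\,\ot(n-1)}\ot P)=h(P'^{\,\ot n}).
\]
By (\ref{hP}), $h(P)\equiv h(P')$ modulo infinitely many primes, so $h(P)=h(P')$.

Thus $h$ vanishes on the kernel of the natural map $K(\B)\to\Gr(\B)$. The functions
$\dim\Hom(P_L,-)$ form a basis of the dual of $\Gr(\B)\ot\Q$. So there are
$q_L\in\Q$ such that
\[
 \dim\Hom(\one,P)=\sum_Lq_L\dim\Hom(P_L,P)\qquad\text{for all projective }P.
\]
Projective objects are injective, and the functions $\dim\Hom(-,P)$ with $P$
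indecomposable injective also form a basis of that dual. It follows that
\[
 [\one]=\sum_Lq_L[P_L]\qquad\text{in }\Gr(\B)\ot\Q .
\]

Consider the scalar $\delta(X)=\ev_X\,c_{X,X^*}\,\coev_X$. It is the quantum trace of
the Drinfeld morphism $X\to X^{**}$, which is natural in $X$. So $\delta$ is additive
on short exact sequences \cite[Section 4.7]{EGNO}. Since $\delta(\one)=1$, we have
$\delta(P_L)\ne0$ for some $L$. Then $\one$ is a direct summand of the projective
object $P_L\ot P_L^*$, and $\B$ is semisimple.
\end{proof}

\section{Tensor categories and Hopf algebras}\label{s3}

\subsection{Finite tensor categories}

Let $\cC$ be a finite tensor category, not necessarily braided. Its center
$\cZ(\cC)$ is a factorizable braided finite tensor category of Frobenius--Perron
dimension $\FP(\cC)^2$ \cite[Sections 7.16 and 8.6]{EGNO}. It is semisimple if and
only if $\cC$ is (\cite{ENO1}, \cite{EO}). Following \cite{E}, we call
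$N(\cZ(\cC))$ the \emph{quasi-exponent} of $\cC$. Theorems \ref{vafa}, \ref{cauchy}
and \ref{ss}, applied to $\cZ(\cC)$, give the following.

\begin{thm}[Cauchy's theorem]\label{cat}
Let $\cC$ be a finite tensor category. For a prime $p$, the following are
equivalent:
\begin{enumerate}
\item $p$ divides the quasi-exponent of $\cC$;
\item $\FP(\cC)$ lies in some prime ideal above $p$;
\item $\FP(\cC)$ lies in every prime ideal above $p$.
\end{enumerate}
Moreover, if $\cC$ is not semisimple, then some monodromy in $\cZ(\cC)$ is not
diagonalizable, and hence has infinite order.
\end{thm}

Etingof, Nikshych and Ostrik conjectured in \cite{ENO1} that every fusion category
is pivotal. We obtain the odd-dimensional case.

\begin{cor}\label{piv}
If $\cC$ is a fusion category and the norm of $\FP(\cC)$ is odd, then $\cC$ is
pivotal.
\end{cor}

\begin{proof}
Let $D$ denote the double dual functor, on $\cC$ or on $\cZ(\cC)$. In a fusion
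category $D^2\cong\id$ as tensor functors \cite[Theorem 2.6]{ENO1}, and the
monodromy of a braided fusion category has finite order \cite{E}. By Theorem
\ref{cat}, $M^N=\id$ in $\cZ(\cC)$ for an odd $N$. The Drinfeld isomorphism
$u:\id\to D$ satisfies $u_X\ot u_Y=u_{X\ot Y}M_{X,Y}$. So its $N$-fold iterate
$\id\to D^N$ is monoidal, and $D\cong\id$ on $\cZ(\cC)$.

A tensor autoequivalence of $\cC$ that induces the trivial braided autoequivalence
of $\cZ(\cC)$ is isomorphic to conjugation by an invertible object
\cite[Theorem 1.1 and Section 4.3]{ENO2}. The order of an invertible object divides
$\FP(\cC)$, so it is odd. Hence an odd power of $D$ is isomorphic to $\id$ on $\cC$.
Since $D^2\cong\id$, we get $D\cong\id$.
\end{proof}

\subsection{Exponents and the order of the antipode}

Let $H$ be a finite-dimensional Hopf algebra with antipode $S$. Let $D(H)$ be its
Drinfeld double, with $R$-matrix $\mathcal R$ and Drinfeld element $u$, and put
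$\mathcal M=\mathcal R_{21}\mathcal R$. Conjugation by $u$ is the square of the
antipode of $D(H)$, and
\begin{equation}\label{drin}
 \Delta(u)=\mathcal M^{-1}(u\ot u)=(u\ot u)\,\mathcal M^{-1}.
\end{equation}
The \emph{exponent} $\exp(H)$ is the least $n\ge1$, if there is one, such that
\[
 \sum y_{(1)}S^{-2}(y_{(2)})\cdots S^{-2n+2}(y_{(n)})=\varepsilon(y)1
 \qquad\text{for all }y\in H.
\]
It equals the order of $u$, and it is finite when $H$ is semisimple \cite{EG2}. The
\emph{quasi-exponent} $\qexp(H)$ is the least $n\ge1$ such that $u^n$ is unipotent
\cite{EG3}.

We use two classical theorems. The order of a grouplike element divides the
dimension \cite{NZ}. The fourth power of the antipode is the composite of the
commuting conjugations by a grouplike element of $H$ and one of $H^*$ \cite{R}. In
particular, the order of $S^4$ divides $\dim H$.

\begin{thm}\label{hopf}
Let $H$ be a finite-dimensional Hopf algebra.
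\begin{enumerate}
\item The integers $\dim H$ and $\qexp(H)$ have the same prime divisors.
\item Every prime dividing the order of $S^2$ divides $\dim H$. If $\dim H$ is odd,
then the order of $S^2$ divides $\dim H$.
\item The exponent of $H$ is finite if and only if $H$ is semisimple.
\end{enumerate}
\end{thm}

\begin{proof}
Let $d=\dim H$, and let $\cC$ be the category of finite-dimensional $H$-modules.
Then $\FP(\cC)=d$, and $\cZ(\cC)$ is the category of $D(H)$-modules, on which the
monodromy is the action of $\mathcal M$. Denote by a subscript $s$ the semisimple
part in the multiplicative Jordan decomposition. Then $N=N(\cZ(\cC))$ is the order
of $\mathcal M_s$, and $\qexp(H)$ is the order of $u_s$. By Theorem \ref{cat}, $N$
and $d$ have the same prime divisors.

By (\ref{drin}), $\Delta(u_s)=\mathcal M_s^{-1}(u_s\ot u_s)$, and the two factors
commute. Hence $N$ divides $\qexp(H)$. It also follows that $u_s^N$ is grouplike, so
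its order divides $\dim D(H)=d^2$. Thus $\qexp(H)$ divides $Nd^2$, which proves (1).

Conjugation by $u$ has finite order, so it coincides with conjugation by $u_s$. As
$H$ is a Hopf subalgebra of $D(H)$, the order of $S^2$ divides $\qexp(H)$. This
proves the first part of (2). If $d$ is odd, then $S^2$ has odd order. Its order is
then equal to that of $S^4$, which divides $d$.

Finally, if $u^n=1$, then $\mathcal M^n=1$ by (\ref{drin}), so $\cC$ is semisimple by
Theorem \ref{cat}. The converse was recalled above.
\end{proof}

\begin{rema}\label{direct}
The fact that $S^2$ has odd order when $d=\dim H$ is odd can also be proved
directly. On $H^{\ot(n-1)}$, consider the cyclic operator of Connes and Moscovici,
\[
 \tau(y_1\ot\cdots\ot y_{n-1})=\Delta^{(n-2)}(Sy_1)\cdot(y_2\ot\cdots\ot y_{n-1}\ot1).
\]
It satisfies $\tau^n=(S^2)^{\ot(n-1)}$ (see \cite{CM,Cr}), and it is defined over
the field $k$ generated by the structure constants of $H$. Let $\sigma$ be the
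$2$-part of $S^2$. Since $S^4$ has odd order, $\sigma^2=\id$, so $t=\tr\,\sigma$ is an
odd integer.

Take $n=2^j$. The $(-1)$-eigenspace of $\sigma^{\ot(n-1)}$ is defined over $k$ and
has dimension $(d^{\,n-1}-t^{\,n-1})/2$. The eigenvalues of $\tau$ on it are roots of
unity of order divisible by $2^{j+1}$. By Lemma \ref{galois},
$d^{\,n-1}\equiv t^{\,n-1}\pmod{2^{j-b}}$. Since $d^{\,n}\equiv t^{\,n}\equiv1
\pmod{2^j}$, we get $d\equiv t\pmod{2^{j-b}}$. This holds for all large $j$, so $t=d$
and $\sigma=\id$.
\end{rema}

\subsection{Hopf algebras of dimension $pq$}

We recall the following theorem of Ng.

\begin{thm}[\cite{N1}]\label{ng}
Let $p\le q$ be odd primes, and let $H$ be a nonsemisimple Hopf algebra of dimension
$pq$. Then $S^{4p}=\id$, and $\tr\,S^{2p}$ is an integer divisible by $p^2$.
\end{thm}

\begin{thm}\label{pq}
Let $p$ and $q$ be distinct primes. Every Hopf algebra of dimension $pq$ is
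isomorphic to a group algebra or to the dual of a group algebra.
\end{thm}

\begin{proof}
By \cite{EG1,GW}, it suffices to show that such a Hopf algebra $H$ is semisimple. We
may assume $p<q$. The case $p=2$ is the main theorem of \cite{N2}, so let $p$ be
odd, and suppose that $H$ is not semisimple. By Theorem \ref{ng}, the order of $S^2$
divides $2p$. By Theorem \ref{hopf}, this order is odd. Hence $S^{2p}=\id$ and
$\tr\,S^{2p}=pq$. This is not divisible by $p^2$, contradicting Theorem \ref{ng}.
\end{proof}

\end{document}
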